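\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\di}{d_\infty}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\av}{av}

\title{Heat flows from arbitrary quasi-isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the harmonic map heat flow starting from any continuous quasi-isometry of $\HH^n$, $n\geq2$, converges uniformly and exponentially fast to a harmonic map. For $n\geq 3$ we find the worst-case convergence time up to an additive constant, and we show that the harmonic extension of a $K$-quasiconformal map has Lipschitz constant $O(K)$, which is the optimal order. More generally, for coarsely Lipschitz maps from a complete manifold with Ricci curvature bounded below to a pinched or symmetric Hadamard manifold, the stability condition of Riestenberg and Smillie is necessary and sufficient for all heat flows in a bounded distance class to converge uniformly to one map. A coarse embedding of a noncollapsed manifold into a pinched target satisfies this condition exactly when the domain has a spectral gap.
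\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{The convergence problem for the heat flow}
Eells and Sampson \cite{ES} proposed to deform a map $\phi:X\to Y$ into a harmonic one by solving
\begin{equation}\label{eq:HE}
\partial_t u=\tau(u)\quad\text{on }X\times(0,\infty),\qquad u(\cdot,0)=\phi,
\end{equation}
where $\tau$ is the tension field. This succeeds when the manifolds are compact and $Y$ has nonpositive curvature \cite{ES,Hartman,Hamilton}. For maps of infinite energy on a noncompact domain, the classical convergence theorems require $\tau(\phi)$ to decay at infinity \cite{LiTam,Wang}. A general quasi-isometry of hyperbolic space $\HH^n$ has no such decay.

Lemm and Markovic \cite{LM} overcame this for one choice of initial map. Given a $K$-quasiconformal map $f$ of $\Sph^{n-1}$, $n\geq3$, they construct a ``good extension'' of $f$, whose tension is small at most points. They prove that its heat flow converges pointwise to a harmonic quasi-isometry $\mathcal H(f)$, with quasi-isometry constants that depend in an unspecified way on $K$.

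\subsection{The Schoen-Li-Wang conjecture and its extensions}
The existence and uniqueness of $\mathcal H(f)$ is the Schoen-Li-Wang conjecture. For uniqueness see \cite{LiWang}. Existence is due to Markovic for $n=2,3$ \cite{M2,M3} and follows from \cite{LM} for $n\geq3$. Benoist and Hulin extended the result to rank one symmetric spaces \cite{BH1}, to coarse embeddings between pinched Hadamard manifolds \cite{BH2}, and to domains that are convex cocompact quotients \cite{BH3}. See also \cite{SW,Tosic}, and \cite{MY} for effective constants when $n=2$.

The work closest to ours is that of Riestenberg and Smillie \cite{RS}. They introduce a condition called \emph{stability}, and prove that a stable coarsely Lipschitz map from a complete manifold with Ricci curvature bounded below to a proper CAT(0) space is at bounded distance from a harmonic map. They prove uniqueness when the domain has a cocompact isometry group and the target is a symmetric space.

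These later results are obtained by elliptic methods. To our knowledge, \cite{LM} has remained the only convergence theorem for \eqref{eq:HE} with general quasiconformal boundary values.

\subsection{Main results}
We write $\di(\phi,\psi)=\sup_xd(\phi(x),\psi(x))$. The solution of \eqref{eq:HE} at time $t$ is denoted by $u_t$ or $u_t^\phi$; see Proposition \ref{prop:HE}. Our first result treats every extension of $f$.

\begin{thm}\label{thm:hyp}
Let $n\geq3$ and $K\geq1$. There are $C=C(n,K)$ and $\omega=\omega(n,K)>0$ such that the following holds for every $K$-quasiconformal map $f$ of $\Sph^{n-1}$, with $h=\mathcal H(f)$ and $v=n-1$.
\begin{enumerate}[label=(\roman*)]
\item If $\phi$ is any continuous quasi-isometric extension of $f$ and $D=\di(\phi,h)$, then
\begin{equation}\label{eq:main}
\di(u_t,h)\leq
\begin{cases}
D-vt+C, & 0\leq t\leq D/v,\\
Ce^{-\omega(t-D/v)}, & t\geq D/v.
\end{cases}
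\end{equation}
\item For every $D\geq0$ there is such a $\phi$ with $\di(u_t,h)\geq D-vt$ for all $t$.
\item There is a constant $C_n$, depending only on $n$, such that $|dh|\leq C_nK$ and
\[
K^{-1}d(x,z)-C_nK\leq d(h(x),h(z))\leq Kd(x,z)+C_nK .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Every quasi-isometric extension of the $K$-quasiconformal map $\zeta\mapsto|\zeta|^{K-1}\zeta$ stretches the vertical axis by the asymptotic factor $K$. So the order of the Lipschitz bound in (iii) is optimal. Both regimes of \eqref{eq:main} already occur for $f=\mathrm{id}$. Indeed, in the upper half space, $u_t(x,s)=(x,e^{\rho(t)}s)$ solves \eqref{eq:HE} when $e^{2\rho(t)}=1+(e^{2D}-1)e^{-2(n-1)t}$.
\end{rmk}

Next we determine when this behavior occurs in general. \emph{Throughout, $X$ is a connected complete Riemannian $n$-manifold with $\mathrm{Ric}\geq-\kappa$, $Y$ is a Hadamard manifold of dimension $m\geq 1$, and $F:X\to Y$ is continuous and coarsely Lipschitz:}
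\[
d(F(x),F(z))\leq L\,d(x,z)+A .
\]
Continuity can always be arranged by a bounded perturbation \cite{RS}. Let $[F]$ be the set of continuous maps $\phi$ with $\di(\phi,F)<\infty$. Let $P_t=e^{t\Delta}$ be the heat semigroup of $X$ and let $d_y=d(y,\cdot)$. Put
\[
S_F(t)=\inf_{x\in X,\ y\in Y}\big(P_t(d_y\circ F)(x)-d_y(F(x))\big),\qquad
\ell(F)=\lim_{t\to\infty}\frac{S_F(t)}t .
\]
Borrowing a term from \cite{RS}, we call $\ell(F)$ the \emph{drift}. It is positive exactly when $S_F(t)\geq1$ for some $t$, and this is the heat kernel form of their stability condition. We call $Y$ \emph{pinched} if $m\geq2$ and its sectional curvatures lie in $[-b^2,-1]$ for some $b$.

\begin{thm}\label{thm:iff}
Let $Y$ be pinched, or a symmetric space of any rank. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\ell(F)>0$.
\item There is $h\in[F]$ such that $\di(u^\phi_t,h)\to0$ for every $\phi\in[F]$.
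\end{enumerate}
In this case $h$ is the unique harmonic map in $[F]$, and for each $0<v<\ell(F)$ there are $C,\omega>0$ such that \eqref{eq:main} holds for all $\phi\in[F]$. This fails for every $v>\ell(F)$.
\end{thm}

For embeddings, condition (a) is a property of the domain alone. We call $F$ a \emph{coarse embedding} if the preimages of unit balls have uniformly bounded diameter. We call $X$ \emph{noncollapsed} if $\inf_x\vol B(x,1)>0$, and we write $\lambda_0(X)$ for the bottom of the $L^2$ spectrum of $-\Delta$.

\begin{thm}\label{thm:gap}
Let $X$ be noncollapsed, $Y$ pinched and $F$ a coarse embedding. Then $\ell(F)>0$ if and only if $\lambda_0(X)>0$, and in that case
\[
\ell(F)\geq\frac{4\lambda_0(X)}{(m-1)b}.
\]
\end{thm}

Equality holds for every quasi-isometry of $\HH^n$, $n\geq3$, by \eqref{eq:exact} below.

\begin{cor}\label{cor:gap}
If $X$ is noncollapsed and $\lambda_0(X)>0$, then every continuous coarse embedding of $X$ into a pinched Hadamard manifold is at bounded distance from a unique harmonic map. Its heat flow converges to that map uniformly and exponentially fast.
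\end{cor}

This covers quasi-isometries of $\HH^2$. It also extends the existence and uniqueness theorem for coarse embeddings in \cite{BH2}, since $X$ need not be negatively curved, simply connected or Gromov hyperbolic.

\subsection{A sketch of the proofs}
We never estimate the tension field. Instead we follow the distance from $u_t$ to a reference map, by means of \emph{two key results}.
\begin{enumerate}
\item[(I)] \textbf{Theorem \ref{thm:far}} says that while this distance is large, its worst-case speed of decrease is $\ell(F)$.
\item[(II)] \textbf{Theorem \ref{thm:near}} says that once the distance to a harmonic map of positive drift is bounded, it shrinks by a fixed factor in unit time. Otherwise the displacement would be an almost parallel vector field on a large ball. It would then be close to the gradient of a single Busemann function, and that function would have almost no drift.
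\end{enumerate}
For the endpoint $v=n-1$ in Theorem \ref{thm:hyp}, we replace (I) by a maximum principle for a relative entropy of visual measures. The bounds in (iii) come from comparing half-spaces in the domain and the target.

\subsection{Discussion}
The upper bound in (I) is a parabolic version of the interior estimates of \cite{BH1,RS}. In particular, the use of a quadrilateral inequality in place of negative curvature comes from \cite{RS}, as does the observation that stability forces $\lambda_0(X)>0$. Result (II) quantifies the classical uniqueness argument of Hartman \cite{Hartman}. The bound in Theorem \ref{thm:gap} is modeled on the inequalities between spectrum, entropy, drift and volume growth for covering manifolds \cite{Kaimanovich,Ledrappier}. Up to a term depending only on the point of the domain, our entropy is the function minimized by the barycentric extension \cite{DE,BCG}.

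Section \ref{sect:ex} shows that Theorem \ref{thm:iff} fails for general Hadamard targets. It also shows that Corollary \ref{cor:gap} fails for symmetric targets, even for quasi-isometric embeddings between symmetric spaces of equal rank. We do not determine the best values of $\omega$ and $C_n$ in Theorem \ref{thm:hyp}, or whether $v=\ell(F)$ is always allowed in Theorem \ref{thm:iff}.

\section{Preliminaries}

\subsection{The domain}
Let $W_t$ be the Brownian motion generated by $\Delta$, so that $P_tg(x)=\EE_xg(W_t)=\int p_t(x,z)g(z)\,dz$. By Laplacian comparison and It\^o's formula for the radial process \cite[Section 3.5]{Hsu}, we have $\sqrt{1+d(x,W_s)^2}\leq1+c_0s+M_s$. Here $c_0=c_0(n,\kappa)$ and $M_s$ is a martingale with $M_0=0$ and quadratic variation at most $2s$. Hence
\begin{equation}\label{eq:tail}
\PP_x\Big(\sup_{s\leq t}d(x,W_s)\geq1+c_0t+\lambda\Big)\leq e^{-\lambda^2/4t},\qquad\lambda\geq0 .
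\end{equation}
In particular, there is $C_1=C_1(n,\kappa,L,A)$ such that
\begin{equation}\label{eq:C1}
\big(\EE_x\,d(F(x),F(W_t))^2\big)^{1/2}\leq C_1(1+t).
\end{equation}
The Gaussian bounds of \cite{LiYau,SC} and volume comparison give
\begin{equation}\label{eq:kernel}
C^{-1}\leq p_t(x,z)\vol B(x,r)\leq C\quad\text{for }z\in B(x,r),\ 0<t_0\leq t\leq t_1,
\end{equation}
with $C=C(n,\kappa,r,t_0,t_1)$. They also show that $p_1$ is bounded if $X$ is noncollapsed.

Write $\av$ for the volume average and $\gamma_{zz'}$ for a minimal geodesic from $z$ to $z'$. The segment inequality \cite[Theorem 2.11]{CC} states that for $g\geq0$,
\begin{equation}\label{eq:segment}
\av_{z,z'\in B(x,r)}\int_{\gamma_{zz'}}g\leq C(n,\kappa,r)\av_{B(x,2r)}g .
\end{equation}

Let $w$ be continuous with polynomial growth on $X\times[0,t]$ and $C^2$ at positive times. If $(\Delta-\partial_t)w=Q\geq0$, then
\begin{equation}\label{eq:duhamel}
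P_tw_0(x)-w_t(x)=\int_0^tP_{t-s}Q_s(x)\,ds\geq0 .
\end{equation}
To see this, apply It\^o's formula to $w(W_s,t-s)$, stopped on leaving a large ball or just before $s=t$. Then pass to the limit using \eqref{eq:tail} and monotone convergence.

\subsection{The target and the drift}
Busemann functions $\beta$ on $Y$ are convex and $C^2$, and $|\nabla\beta|=1$ \cite{HI}. Any four points of $Y$ satisfy Reshetnyak's inequality \cite[Section 2.1]{KS}
\begin{equation}\label{eq:quad}
d(p,z)^2+d(y,q)^2\leq d(p,y)^2+d(q,z)^2+2\,d(p,q)\,d(y,z).
\end{equation}

The function $S_F$ is superadditive, and $|S_F(t)|\leq C_1(1+t)$. So the limit $\ell(F)$ exists and $S_F(t)\leq\ell(F)t$. Since $|S_F-S_\phi|\leq2\di(F,\phi)$, the drift is constant on $[F]$. Moreover,
\begin{equation}\label{eq:Sbeta}
S_F(t)=\inf_{x,\beta}\big(P_t(\beta\circ F)(x)-\beta(F(x))\big).
\end{equation}
Indeed, every Busemann function is a limit of functions $d_y-\mathrm{const}$. Conversely, $\beta-\beta(p)\leq d_y-d_y(p)$ for the Busemann function of a ray from $p$ through $y$.

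\subsection{The heat equation}
The following facts are standard. We prove them in Appendix \ref{app} because our initial maps are only continuous.

\begin{prop}\label{prop:HE}
\begin{enumerate}[label=(\roman*)]
\item If $0<\delta\leq1$ and a solution of $\partial_tu=\tau(u)$ maps $B(x,1)\times[t-\delta,t]$ into a ball of radius $R$, then $|du|(x,t)\leq C(n,\kappa)R/\sqrt\delta$.
\item For each $\phi\in[F]$ there is a unique continuous solution of \eqref{eq:HE}, smooth for $t>0$, such that $\di(u_t,F)$ is bounded on bounded time intervals. For $\phi,\psi\in[F]$, the distance $\di(u_t^\phi,u_t^\psi)$ is nonincreasing in $t$.
\end{enumerate}
\end{prop}

By (i), harmonic maps in $[F]$ are Lipschitz. For $g\in C^2(Y)$ we have $(\Delta-\partial_t)(g\circ u)=\operatorname{tr}\Hess g(du,du)$. So \eqref{eq:duhamel} gives
\begin{equation}\label{eq:convex}
g\circ u_t\leq P_{t-s}(g\circ u_s),\qquad 0\leq s\leq t,
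\end{equation}
for $g=\beta$, $g=d_y^2$ and $g=d_y=\lim_{\eps\to0}(\eps+d_y^2)^{1/2}$. Taking $y=F(x)$ yields
\begin{equation}\label{eq:apriori}
\di(u_t,F)\leq\di(\phi,F)+C_1(1+t).
\end{equation}

\section{Two key results and the proof of Theorem \ref{thm:iff}}

\subsection{Linear decay at large distance}
Define
\[
\Theta_t(D)=\sup\{\di(u_t^\phi,F):\phi\in[F],\ \di(\phi,F)\leq D\}.
\]
The first key result holds for every Hadamard target and for either sign of the drift.

\begin{thm}\label{thm:far}
For every real $v<\ell(F)$ there is $C$ such that for all $t,D\geq0$,
\[
D-\ell(F)t\leq\Theta_t(D)\leq\max\{D-vt,0\}+C .
\]
\end{thm}

With $D=0$ and Proposition \ref{prop:HE} (ii), this also gives the speed of escape: $t^{-1}\di(u^\phi_t,F)\to\max\{-\ell(F),0\}$ for every $\phi\in[F]$.

\subsection{Exponential decay at bounded distance}

\begin{thm}\label{thm:near}
Let $Y$ be pinched or symmetric, with curvature at least $-b^2$, where $b\geq1$. Let $h:X\to Y$ be harmonic, with $|dh|\leq\Lambda$ and $S_h(T)\geq b^2\Lambda^2+2$ for some $T\geq1$. For every $D_0$ there is $\omega=\omega(n,\kappa,b,\Lambda,T,D_0)>0$ such that
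\[
\di(u_1^\phi,h)\leq e^{-\omega}\di(\phi,h)
\]
for all $\phi\in[h]$ with $\di(\phi,h)\leq D_0$.
\end{thm}

We now deduce Theorem \ref{thm:iff} from these two results.

\subsection{Positive drift implies convergence}
Assume (a). Bounded maps have zero drift, so $X$ is noncompact. A harmonic map in $[F]$ exists by \cite{RS}, but we can also obtain one from the flow. Fix a smooth $\phi\in[F]$. By Theorem \ref{thm:far}, $M=\sup_t\di(u_t,\phi)$ is finite. For a smooth compact domain $\Omega$, let $h_\Omega$ be the harmonic map equal to $\phi$ on $\partial\Omega$ \cite{Hamilton}. The function $d(u,h_\Omega)^2$ is a subsolution of the heat equation and is at most $M^2$ on $\partial\Omega$. Its upper limit as $t\to\infty$ is therefore at most $M^2$ on $\Omega$, and so $d(\phi,h_\Omega)\leq2M$. Let $\Omega$ exhaust $X$. By Proposition \ref{prop:HE} (i) and elliptic regularity, a subsequence converges to a harmonic map $h\in[F]$.

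Let $0<v<\ell(F)=\ell(h)$. Theorem \ref{thm:far}, applied to $h$ in place of $F$, gives the first line of \eqref{eq:main}. In particular $\di(u_{D/v},h)\leq C$. Since $h$ is Lipschitz and $S_h(T)\to\infty$, we can iterate Theorem \ref{thm:near} from time $D/v$ on. This gives the second line, and hence (b).

Any harmonic map in $[F]$ is a stationary solution, so it equals $h$. Finally, suppose \eqref{eq:main} holds for some $v>0$. The lower bound in Theorem \ref{thm:far} at $t=D/v$ gives $D(1-\ell(F)/v)\leq C$ for all $D$. Thus $v\leq\ell(F)$.

\subsection{Convergence implies positive drift}
Assume (b). Since $\di(u_s^h,u^\phi_{t+s})\leq\di(h,u_t^\phi)\to0$, the map $h$ is stationary. It is therefore harmonic and Lipschitz. It is not constant, because otherwise the other constant maps would violate (b).

We first check that every closed ball $B\subset X$ satisfies
\begin{equation}\label{eq:occupation}
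\sup_{x\in X}\int_0^TP_t1_B(x)\,dt=o(T)\qquad\text{as }T\to\infty .
\end{equation}
The function $g=(1+d_y^2)^{1/2}\circ h$ is Lipschitz and subharmonic, and $\Delta g>0$ where $dh\neq0$. If $\vol X$ were finite, integrating $\Delta g$ against cutoffs with gradients tending to zero would give $\Delta g=0$. So $\vol X=\infty$, and the spectral theorem gives $\|P_t1_B\|_2\to0$. As $P_{t+1}1_B(x)\leq p_2(x,x)^{1/2}\|P_t1_B\|_2$, we get $P_t1_B\to0$ uniformly on $B$. By the strong Markov property, the supremum in \eqref{eq:occupation} may be taken over $B$. This proves \eqref{eq:occupation}.

Suppose that $\ell(F)\leq0$, so that $S_h\leq0$. We construct an initial map violating (b). Fix $o\in X$ and put $r_1=0$. Given $r_j$, let $B=\overline B(o,r_j+1)$, and choose $T\geq2j$ such that the left side of \eqref{eq:occupation} is at most $T/32$. By \eqref{eq:Sbeta} there are $x_j$ and $\beta_j$ such that
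\[
P_t(\beta_j\circ h)(x_j)\leq\beta_j(h(x_j))+\tfrac14
\]
for $t=T$. Since $\beta_j\circ h$ is subharmonic, the same holds for all $t\leq T$. Choose $t_j\in[T/2,T]$ with $P_{t_j}1_B(x_j)\leq1/16$. Then choose $r_{j+1}\geq r_j+3$ so large that
\[
A_j=\{z:r_j+1\leq d(o,z)\leq r_{j+1}-1\}\quad\text{satisfies}\quad P_{t_j}1_{A_j}(x_j)\geq\tfrac78 .
\]
Put $\chi(z)=\min\{1,\min_j|d(o,z)-r_j|\}$ and define
\[
\phi(z)=\exp_{h(z)}\big(-\chi(z)\nabla\beta_j\big)\qquad\text{for }r_j\leq d(o,z)\leq r_{j+1}.
\]
This map is continuous and $\di(\phi,h)\leq1$. The function $\beta_j\circ\phi-\beta_j\circ h$ equals $-1$ on $A_j$ and is at most $1$ elsewhere. By \eqref{eq:convex},
\[
\beta_j(u_{t_j}(x_j))\leq\beta_j(h(x_j))+\tfrac14-\tfrac78+\tfrac18 .
\]
So $\di(u_{t_j},h)\geq1/2$ while $t_j\to\infty$, which contradicts (b). This proves Theorem \ref{thm:iff}. \qed

\section{Proof of Theorem \ref{thm:far}}

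\subsection{The lower bound}
Given a Busemann function $\beta$, let $\phi=\exp_F(-D\nabla\beta)$. Then $\di(\phi,F)=D$ and $\beta\circ\phi=\beta\circ F-D$. By \eqref{eq:convex},
\begin{equation}\label{eq:push}
d(u_t(x),F(x))\geq D-\big(P_t(\beta\circ F)(x)-\beta(F(x))\big).
\end{equation}
Now \eqref{eq:Sbeta} gives $\Theta_t(D)\geq D-S_F(t)\geq D-\ell(F)t$.

\subsection{The upper bound}
Fix $T\geq2$ so large that $S_F(t)\geq vT+2C_1+1$ for all $t\in[T-1,T]$.

\begin{lm}\label{lm:step}
There is $D_0>0$ such that $\Theta_T(D)\leq D-vT$ for all $D\geq D_0$.
\end{lm}

\begin{proof}
Let $D\geq1+|v|T$ and $\di(\phi,F)\leq D$. Fix $x\in X$ and put $p=F(x)$, $y=u_T(x)$, $R=d(p,y)$. Suppose that $R>D-vT$. No constant below depends on $D$, $\phi$ or $x$.

\emph{Step 1: the energy is $O(D)$.} Since $(\Delta-\partial_t)(d_p^2\circ u)\geq2|du|^2$, we get from \eqref{eq:duhamel} and \eqref{eq:C1} that
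\[
2\int_0^TP_{T-s}|du_s|^2(x)\,ds\leq\big(D+C_1(1+T)\big)^2-(D-vT)^2\leq CD .
\]
Choose $s\in(0,1)$ such that $g=u_s$ satisfies $P_{T-s}|dg|^2(x)\leq CD$. By \eqref{eq:apriori}, $\di(g,F)\leq D':=D+2C_1$.

\emph{Step 2: the oscillation is $o(D)$.} Let $Z,Z'$ be independent random points with density $p_{T-s}(x,\cdot)$. Let $E_r$ be the event that both lie in $B(x,r)$. On $E_r$ we have $d(g(Z),g(Z'))^2\leq2r\int_{\gamma_{ZZ'}}|dg|^2$. Apply in turn the upper bound in \eqref{eq:kernel}, then \eqref{eq:segment}, the lower bound in \eqref{eq:kernel} and Step 1. This gives
\[
\EE\big[d(g(Z),g(Z'))^2;E_r\big]\leq C(r)D .
\]
Off $E_r$ we use $d(g(Z),g(Z'))\leq2D'+d(F(Z),F(Z'))$. By \eqref{eq:tail}, $\PP(E_r^c)\leq\eps(r)$, where $\eps(r)\to0$ as $r\to\infty$. Hence
\[
\|d(g(Z),g(Z'))\|_{L^2}\leq\sqrt{C(r)D}+2D'\sqrt{\eps(r)}+2C_1(1+T).
\]
Since $r$ is arbitrary, the left side is $o(D)$ as $D\to\infty$, uniformly in $\phi$ and $x$. By \eqref{eq:convex}, every $q\in Y$ satisfies
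\begin{equation}\label{eq:jensen}
d(q,y)^2\leq\EE\,d(q,g(Z'))^2 .
\end{equation}
Taking $q=g(Z)$ and integrating, we obtain $\|d(y,g(Z))\|_{L^2}=o(D)$.

\emph{Step 3: the quadrilateral.} Apply \eqref{eq:quad} with $q=F(Z)$ and $z=g(Z)$, and take expectations. By \eqref{eq:jensen}, $\EE\,d(p,g(Z))^2\geq d(p,y)^2$. Therefore
\[
\EE\,d(y,F(Z))^2\leq D'^2+2C_1(1+T)\,\|d(y,g(Z))\|_{L^2}\leq(D'+1)^2
\]
once $D$ is large. It follows that
\[
R+S_F(T-s)\leq\EE\,d(y,F(Z))\leq D+2C_1+1 .
\]
By the choice of $T$ this gives $R\leq D-vT$, a contradiction.
\end{proof}

The function $\Theta_t$ is nondecreasing and $\Theta_{t+s}\leq\Theta_t\circ\Theta_s$. The lemma gives $\Theta_T(D)\leq\max\{D,D_0\}-vT$ for all $D$. By induction, $\Theta_{jT}(D)\leq\max\{D-jvT,0\}+D_0$ for all integers $j\geq0$. Intermediate times are covered by \eqref{eq:apriori}. \qed

\section{Proof of Theorem \ref{thm:near}}

\subsection{What is needed from the target}
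Let $\cR_\xi\eta=-R(\eta,\xi)\xi$. This is a symmetric operator with $0\leq\cR_\xi\leq b^2|\xi|^2$. Put
\[
\sigma(\xi,\eta)=|\xi\wedge\eta|\ \text{ if $Y$ is pinched},\qquad
\sigma(\xi,\eta)=\langle\cR_\xi\eta,\eta\rangle^{1/2}\ \text{ otherwise}.
\]
In both cases $\sigma$ is a seminorm in each variable, it is invariant under parallel transport, and
\begin{equation}\label{eq:sigma}
\sigma(\xi,\eta)\leq b|\xi||\eta|,\qquad
\sigma(\xi,\eta)^2\leq\langle\cR_\xi\eta,\eta\rangle\leq b^2\sigma(\xi,\eta)^2 .
\end{equation}
If $\beta$ is a Busemann function and $N=-\nabla\beta$, then
\begin{equation}\label{eq:hess}
|\nabla_\eta N|\leq b\,\sigma(N,\eta).
\end{equation}
In the pinched case this holds because $\Hess\beta$ annihilates $N$ and has norm at most $b$ \cite{HI}. In the symmetric case $\cR_N$ is parallel along the flow lines of $N$, and solving the Jacobi equation gives $\Hess\beta=\cR_N^{1/2}$.

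\subsection{The displacement is almost parallel}
Let $0<D=\di(\phi,h)\leq D_0$. Consider the vector field $V=D^{-1}\exp_h^{-1}u$ along $h$. By Proposition \ref{prop:HE} (ii), $|V|\leq1$. With $e_i$ an orthonormal frame of $X$, put
\[
w=1-|V|^2,\qquad Q=\sum_i\big(|\nabla_{e_i}V|^2+\sigma(V,dh(e_i))^2\big).
\]

\begin{lm}\label{lm:jacobi}
We have $(\partial_t-\Delta)w\geq2e^{-2b^2D_0}Q$.
\end{lm}

\begin{proof}
Let $\gamma(a)=\exp_h(aDV)$, $0\leq a\leq1$. Let $J_i$ be the Jacobi field along $\gamma$ obtained by differentiating in the direction $e_i$. Then $J_i(0)=dh(e_i)$ and $J_i'(0)=D\nabla_{e_i}V$. Put $E_i=|J_i'|^2+\sigma(\gamma',J_i)^2$, so that $\sum_iE_i(0)=D^2Q$. Both $h$ and $u$ solve the heat equation, so the second variation formula gives
\[
\tfrac12(\Delta-\partial_t)\,d(h,u)^2=\sum_i\int_0^1\big(|J_i'|^2+\langle\cR_{\gamma'}J_i,J_i\rangle\big)\,da\geq\sum_i\int_0^1E_i\,da .
\]
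By \eqref{eq:sigma}, $|J_i''|=|\cR_{\gamma'}J_i|\leq b^2D_0\,\sigma(\gamma',J_i)$. Also $|\frac{d}{da}\sigma(\gamma',J_i)|\leq\sigma(\gamma',J_i')\leq bD_0|J_i'|$ almost everywhere. Hence $|E_i'|\leq2b^2D_0E_i$, and so $E_i\geq e^{-2b^2D_0}E_i(0)$ on $[0,1]$.
\end{proof}

Fix $x\in X$ and let $\eps=w(x,1)\in[0,1]$. We must bound $\eps$ from below. By \eqref{eq:tail}, we can choose $r=r(n,\kappa,b,\Lambda,T)$ such that $B=B(x,r)$ satisfies
\begin{equation}\label{eq:r}
Tb^2\Lambda^2\,\PP_x(W_t\notin B)\leq1\qquad\text{for all }t\leq T .
\end{equation}
From now on $C$ depends only on $n,\kappa,b,\Lambda,T,D_0$.

By Lemma \ref{lm:jacobi} and \eqref{eq:duhamel}, we have $P_{1-s}w_s(x)\leq\eps$ for all $s\in[0,1]$, and $\int_0^1P_{1-s}Q_s(x)\,ds\leq C\eps$. So there is $s\in(0,1/2)$ with $P_{1-s}(w_s+Q_s)(x)\leq C\eps$. We fix this time and drop it from the notation. By \eqref{eq:kernel},
\begin{equation}\label{eq:small}
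\av_B\,(w+Q)+\av_{B(x,2r)}Q\leq C\eps .
\end{equation}

\subsection{Comparison with a Busemann function}
By \eqref{eq:small} and \eqref{eq:segment}, there is $z_0\in B$ such that
\[
w(z_0)+\av_{z\in B}\int_{\gamma_{z_0z}}Q\leq C\eps .
\]
Choose a Busemann function $\beta$ such that $V(z_0)$ is a nonnegative multiple of $N=-\nabla\beta$ at $h(z_0)$. Let $g=|N\circ h-V|$. Then $g(z_0)=1-|V(z_0)|\leq w(z_0)$. For a unit vector $e$, \eqref{eq:hess} and \eqref{eq:sigma} give
\begin{equation}\label{eq:dN}
|\nabla_{dh(e)}N|\leq b\,\sigma(V,dh(e))+b\,\sigma(N-V,dh(e))\leq b\sqrt Q+b^2\Lambda g .
\end{equation}
Thus $|g'|\leq(b+1)\sqrt Q+b^2\Lambda g$ along unit speed geodesics. Apply Gronwall's inequality along $\gamma_{z_0z}$, which has length at most $2r$, and then Cauchy-Schwarz. We obtain $\av_Bg\leq C\sqrt\eps$.

Since $h$ is harmonic, $\Delta(\beta\circ h)=-\sum_i\langle\nabla_{dh(e_i)}N,dh(e_i)\rangle$. This function lies in $[0,b^2\Lambda^2]$ everywhere. By \eqref{eq:dN} and \eqref{eq:small}, its average over $B$ is at most $C\sqrt\eps$. Therefore \eqref{eq:Sbeta} and \eqref{eq:duhamel} yield
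\[
b^2\Lambda^2+2\leq S_h(T)\leq\int_0^TP_t\Delta(\beta\circ h)(x)\,dt\leq b^2\Lambda^2+1+C\sqrt\eps .
\]
The three terms on the right come from the times $t\leq1$, from the complement of $B$ by \eqref{eq:r}, and from $B\times[1,T]$ by \eqref{eq:kernel}. Hence $\eps\geq C^{-2}$. Since $x$ was arbitrary, $\di(u_1,h)^2\leq(1-C^{-2})D^2$. \qed

\section{Proof of Theorem \ref{thm:gap}}

\subsection{A spectral gap implies positive drift}
We prove a more general statement.

\begin{prop}\label{prop:drift}
Let $X$ be noncollapsed with $\lambda_0=\lambda_0(X)>0$, and let $Y$ be Gromov hyperbolic. Suppose there are $a,C>0$ such that $\vol F^{-1}(B(y,R))\leq Ce^{aR}$ for all $y$ and $R$. Then $\ell(F)\geq4\lambda_0/a$.
\end{prop}

In a pinched $Y$, a ball of radius $R$ is covered by $Ce^{(m-1)bR}$ unit balls. Their preimages under a coarse embedding have bounded volume by Bishop's inequality. So the proposition applies with $a=(m-1)b$ and gives the bound in Theorem \ref{thm:gap}.

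\begin{proof}
Let $0<v<4\lambda_0/a$, and choose $r\geq2$ with $av<4\lambda_0(1-1/r)$. A nonnegative solution $w$ of the Dirichlet heat equation on a compact domain satisfies
\[
\frac{d}{dt}\int w^r=-4(1-1/r)\int|\nabla w^{r/2}|^2\leq-4\lambda_0(1-1/r)\int w^r .
\]
By exhaustion, $\|P_t1_E\|_r^r\leq e^{-4\lambda_0(1-1/r)t}\vol E$ for $E\subset X$. Since $p_1$ is bounded, $P_1$ maps $L^r$ boundedly to $L^\infty$. Take $E=F^{-1}(B(y,vt))$. We find $c,C>0$ such that
\begin{equation}\label{eq:escape}
\PP_x\big(d(F(W_t),y)<vt\big)\leq Ce^{-ct}\qquad\text{for all }x\in X,\ y\in Y,\ t\geq1 .
\end{equation}

Fix $x$, $y$ and a large integer $N$. Put $q_j=F(W_j)$ and $p=q_0=F(x)$. Let $y'$ be the point of $[p,y]$ at distance $\min\{N^{3/4},d(p,y)\}$ from $p$. Let $\mathcal G$ be the event that
\begin{itemize}
\item $d(q_{j-1},q_j)\leq\log N$ for $1\leq j\leq N$,
\item $d(p,q_N)\geq vN$, and
\item $d(q_j,y')\geq vj$ for $\sqrt N\leq j\leq N$.
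\end{itemize}
By \eqref{eq:tail} and \eqref{eq:escape}, $\PP_x(\mathcal G)\to1$ as $N\to\infty$, uniformly in $x$ and $y$.

We claim that for large $N$, the Gromov product $(y|q_N)_p$ is less than $N^{3/4}$ on $\mathcal G$. Otherwise $d(p,y')=N^{3/4}$, and by thinness of triangles $y'$ is at bounded distance from $[p,q_N]$. In a $\delta$-hyperbolic space, a path of length at most $\lambda\geq1$ passes within $\delta\log_2\lambda+1$ of every point of the geodesic joining its endpoints \cite[III.H.1.6]{BrH}. Applied to the broken geodesic $q_0q_1\cdots q_N$, this gives some $j$ with $d(q_j,y')\leq C\log N$. But $d(q_j,y')\geq N^{3/4}-\sqrt N\log N$ for $j<\sqrt N$, and $d(q_j,y')\geq v\sqrt N$ for $j\geq\sqrt N$. This contradiction proves the claim.

The quantity $d(y,q_N)-d(y,p)=d(p,q_N)-2(y|q_N)_p$ is thus at least $vN-2N^{3/4}$ on $\mathcal G$. It is always at least $-d(p,q_N)$. By \eqref{eq:C1}, its expectation is at least
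\[
(vN-2N^{3/4})\PP_x(\mathcal G)-C_1(1+N)\PP_x(\mathcal G^c)^{1/2}=vN-o(N).
\]
Hence $\ell(F)\geq v$.
\end{proof}

\subsection{Positive drift implies a spectral gap}
This is noted in \cite{RS}; here is a proof. Suppose $S_F(T)\geq1$. Fix $y$ and let $\psi=e^{-\alpha\,d_y\circ F}$, where $0<\alpha\leq1$. By \eqref{eq:tail} and the inequality $e^{-s}\leq1-s+s^2e^{|s|}$, we have $P_T\psi\leq(1-\alpha+C\alpha^2)\psi$. For small $\alpha$, the Schur test gives $\|P_T\|_{L^2\to L^2}<1$. This means that $\lambda_0(X)>0$. \qed

\section{Proof of Theorem \ref{thm:hyp}}

In this section $X=Y=\HH^n$, $k=n-1\geq2$ and $h=\mathcal H(f)$. As in \cite{LM}, a homeomorphism is $K$-quasiconformal if its linear dilatation is at most $K$ everywhere. The class $[h]$ consists exactly of the continuous quasi-isometric extensions of $f$. We write $\mu_x$ for the visual probability measure on $\Sph^{k}$ seen from $x$. We prove (iii) first.

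\subsection{Half-spaces and the proof of (iii)}
For a closed half-space $H\subset\HH^n$, let $H^*$ be the opposite closed half-space. Let $\partial_\infty H$ be the closed round ball that $H$ determines in $\Sph^k$.

\begin{lm}\label{lm:ring}
There is $a_n>0$ with the following property. Let $g$ be $f$ or $f^{-1}$, and let $H_1,H_2$ be half-spaces with $d(H_1,H_2)>a_nK$. Then there are half-spaces $H_1',H_2'$ such that
\[
g(\partial_\infty H_i)\subset\partial_\infty H_i',\qquad d(H_1',H_2')\geq K^{-1}d(H_1,H_2)-a_n .
\]
\end{lm}

\begin{proof}
Normalize the modulus of rings so that $\{r_1<|\zeta|<r_2\}\subset\RR^k$ has modulus $\log(r_2/r_1)$. The ring between $\partial_\infty H_1$ and $\partial_\infty H_2$ then has modulus $d(H_1,H_2)$. The inner and outer dilatations of $f$ are at most $K^{k-1}$, so $g$ changes moduli of rings by a factor of at most $K$ \cite{Vaisala}. Choose coordinates in which $0\in g(\partial_\infty H_1)$ and $\infty\in g(\partial_\infty H_2)$. By Teichm\"uller's theorem (see \cite{GSV} for all dimensions), a ring of modulus $M>a_n$ separating $0$ from $\infty$ contains a round annulus centered at $0$ of modulus at least $M-a_n$. Its two complementary balls define $H_1'$ and $H_2'$.
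\end{proof}

\begin{lm}[Half-space Lemma]\label{lm:half}
The number
\[
R_0=\sup\{d(h(x),H'):x\in H,\ f(\partial_\infty H)\subset\partial_\infty H'\},
\]
where $H$ and $H'$ range over half-spaces, is at most $C_nK$.
\end{lm}

\begin{proof}
Every $x\in H$ lies on a geodesic with both ends in $\partial_\infty H$. So $R_0<\infty$ by the Morse lemma. Choose $x,H,H'$ as above with $R=d(h(x),H')\geq R_0/2$. We may assume that $R>2a_nK$.

The perpendicular bisector of the shortest segment from $h(x)$ to $H'$ bounds a half-space $G'$ containing $h(x)$, and $d(H',G')=R/2$. Lemma \ref{lm:ring} for $f^{-1}$ gives half-spaces $H_1\supset H$ and $G$ such that $f^{-1}(\partial_\infty G')\subset\partial_\infty G$ and
\begin{equation}\label{eq:xG}
d(x,G)\geq d(H_1,G)\geq\frac R{2K}-a_n>0 .
\end{equation}

The function $\psi=d(h(\cdot),G'^*)$ is subharmonic, and $\psi(x)=R/2$. The map $f$ sends the interior of $\partial_\infty G^*$ into the interior of $\partial_\infty G'^*$. Hence $\psi\leq R_0$ on $G^*$ by the definition of $R_0$. Moreover, $\psi$ vanishes near every interior point of $\partial_\infty G^*$, because $h$ extends $f$ continuously.

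Start Brownian motion at $x$ and stop it when it hits $G$. If it never does, it converges almost surely to an interior point of $\partial_\infty G^*$. By reflection symmetry, it hits $G$ with probability $2\mu_x(\partial_\infty G)$. Optional stopping gives
\[
R_0/4\leq\psi(x)\leq2R_0\,\mu_x(\partial_\infty G).
\]
So $\mu_x(\partial_\infty G)\geq1/8$, which bounds $d(x,G)$ in terms of $n$. The lemma now follows from \eqref{eq:xG}.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $x,z\in\HH^n$ and $\rho=d(h(x),h(z))$. If $d(x,z)>a_nK$, take half-spaces $H_1\ni x$ and $H_2\ni z$ with $d(H_1,H_2)=d(x,z)$. Lemma \ref{lm:ring} gives
\[
\rho\geq K^{-1}d(x,z)-a_n-2R_0 .
\]
This is trivially true for $d(x,z)\leq a_nK$ as well.

For the upper bound we may assume that $\rho-2R_0-2>a_nK$. Take the hyperplanes orthogonal to $[h(x),h(z)]$ at distance $R_0+1$ from its ends. They bound disjoint half-spaces $H_1'\ni h(x)$ and $H_2'\ni h(z)$. Lemma \ref{lm:ring} for $f^{-1}$ gives $H_1,H_2$ with $f(\partial_\infty H_i^*)\subset\partial_\infty H_i'^*$. Since $d(h(x),H_1'^*)>R_0$, we have $x\notin H_1^*$. Likewise $z\notin H_2^*$. Therefore
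\[
d(x,z)\geq d(H_1,H_2)\geq K^{-1}(\rho-2R_0-2)-a_n .
\]
Both distance bounds now follow from Lemma \ref{lm:half}. The bound on $|dh|$ follows from Proposition \ref{prop:HE} (i).
\end{proof}

\subsection{The entropy function}
Since $k\geq2$, the map $f$ and its inverse preserve null sets. For $x,q\in\HH^n$ define
\[
\Phi(x,q)=\frac1k\int\log\frac{d(f_*\mu_x)}{d\mu_q}\;d(f_*\mu_x).
\]
This is natural under isometries of the domain and of the target. Fix $o\in\HH^n$. Let $\beta_\zeta$ be the Busemann function of $\zeta\in\Sph^k$ that vanishes at $o$, and let $\varrho=d(f_*\mu_o)/d\mu_o$. Since $d\mu_x=e^{-k\beta_\zeta(x)}d\mu_o$,
\[
\Phi(x,q)=\int\Gamma\,d\mu_x(\zeta),\qquad
\Gamma=\beta_{f(\zeta)}(q)-\beta_\zeta(x)+\tfrac1k\log\varrho(f(\zeta)).
\]
The density $\varrho$ is the absolute Jacobian of $f^{-1}$. By Gehring's theorem \cite{Gehring}, it lies in $L^{1+\delta}(\mu_o)$ for some $\delta=\delta(n,K)>0$, and its norm is bounded on compact families of $K$-quasiconformal maps. In particular, $\Phi$ is finite and smooth.

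Consider the unit vectors $\theta=\nabla\beta_\zeta(x)$ and $\nu=\nabla\beta_{f(\zeta)}(q)$. We have $\int\theta\,d\mu_x=0$ and $\Hess\beta_\zeta=I-\theta\otimes\theta$, and the Poisson kernel $e^{-k\beta_\zeta}$ is harmonic. Differentiating under the integral sign gives
\begin{equation}\label{eq:derivs}
\begin{gathered}
\nabla_x\Phi=-k\int\Gamma\,\theta\,d\mu_x,\qquad
\Delta_x\Phi=\int(-k+2k)\,d\mu_x=k,\\
\nabla_q\Phi=\bar\nu:=\int\nu\,d\mu_x,\qquad
\nabla_q^2\Phi=\int(I-\nu\otimes\nu)\,d\mu_x,\\
\nabla_x\nabla_q\Phi=-k\int\theta\otimes(\nu-\bar\nu)\,d\mu_x .
\end{gathered}
\end{equation}
Define $\eta\geq0$ by $\eta^2=\int|\nu-\bar\nu|^2d\mu_x=1-|\bar\nu|^2$.

\begin{lm}\label{lm:entropy}
There are $c,C>0$, depending only on $n$ and $K$, such that
\[
|\Phi(x,q)-d(h(x),q)|\leq C,\qquad|\nabla_x\Phi|\leq C,\qquad\eta\leq Ce^{-c\Phi}.
\]
\end{lm}

\begin{proof}
After composing with isometries we may assume that $x=h(x)=o$. By (iii), $f$ then lies in a compact family depending only on $n$ and $K$. So $\|\varrho\|_{1+\delta}\leq C$. Let $\rho=d(o,q)$; by continuity we may assume $\rho>0$. For $\xi\in\Sph^k$, let $s=s(\xi)$ be the sine of half the angle at $o$ between $q$ and $\xi$. Then $e^{\beta_\xi(q)}=e^\rho s^2+e^{-\rho}(1-s^2)$, which implies
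\[
0\leq\rho-\beta_\xi(q)\leq2|\log s|,\qquad
0\leq1-\partial_\rho\beta_\xi(q)\leq2\min\{1,e^{-2\rho}s^{-2}\}.
\]
By H\"older's inequality,
\[
\int|\Gamma-\rho|\,d\mu_o\leq\int\big(2|\log s|+|\log\varrho|\big)\varrho\,d\mu_o\leq C .
\]
This gives the first bound. It also gives the second, because $\nabla_x\Phi=-k\int(\Gamma-\rho)\theta\,d\mu_o$. Finally, by H\"older's inequality again,
\[
\eta^2\leq2(1-\partial_\rho\Phi)\leq4e^{-\rho}+4\int_{\{s\leq e^{-\rho/2}\}}\varrho\,d\mu_o\leq Ce^{-2c\rho}.\qedhere
\]
\end{proof}

Since $\Delta_x\Phi=k$, \eqref{eq:duhamel} gives $P_t\Phi(\cdot,q)=\Phi(\cdot,q)+kt$. By the lemma,
\begin{equation}\label{eq:exact}
|P_t(d_q\circ h)-d_q\circ h-kt|\leq C(n,K)\qquad\text{for all }q\text{ and }t .
\end{equation}
In particular $\ell(h)=k$. Passing to a limit, the same bound holds with a Busemann function in place of $d_q$.

\subsection{Conclusion}
\begin{proof}[Proof of (i)]
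Let $w(x,t)=\Phi(x,u_t(x))$ and $U=du$. By Lemma \ref{lm:entropy}, $w$ differs from $d(h,u)$ by at most $C$, so it is bounded. The chain rule, \eqref{eq:HE} and \eqref{eq:derivs} give $\nabla w=\nabla_x\Phi+U^T\bar\nu$ and
\[
(\Delta-\partial_t)w=k-2k\int\langle U\theta,\nu-\bar\nu\rangle\,d\mu_x+\mathcal Q\geq k-2k\eta|U|+\mathcal Q,
\]
where $\mathcal Q=|U|^2-\int|U^T\nu|^2d\mu_x\geq0$. Note that $\int|U^T\nu|^2d\mu_x\leq|U^T\bar\nu|^2+\eta^2|U|^2$. Where $\eta^2\leq1/2$ we therefore have
\[
\mathcal Q\geq\eta\mathcal Q\geq\eta\big(\tfrac12|U|^2-|U^T\bar\nu|^2\big).
\]
Now use $\frac12|U|^2-2k|U|\geq-2k^2$ and $|U^T\bar\nu|\leq|\nabla w|+C$. At such points we obtain
\[
(\Delta-\partial_t)w\geq k-C_2e^{-cw}(1+|\nabla w|^2),\qquad C_2=C_2(n,K).
\]
Choose $M=M(n,K)\geq\max\{C_2/k,C_2/c\}$ so large that $e^{cw}\geq M$ implies $\eta^2\leq1/2$. On the set $\{e^{cw}\geq M\}$,
\[
(\Delta-\partial_t)e^{cw}\geq c(ke^{cw}-C_2)+c(ce^{cw}-C_2)|\nabla w|^2\geq ck(e^{cw}-M).
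\]
So $\Xi=e^{ckt}(e^{cw}-M)$ is a subsolution wherever it is positive. Applying \eqref{eq:duhamel} to $\max\{\Xi,0\}^3$ gives $\Xi\leq e^{c(D+C)}$. That is,
\[
e^{cw}\leq M+e^{c(D+C-kt)},
\]
which proves the first line of \eqref{eq:main}. For the second line, iterate Theorem \ref{thm:near} from time $D/k$ on. By (iii), \eqref{eq:exact} and the first line, its parameters $\Lambda$, $T$ and $D_0$ depend only on $n$ and $K$.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix a Busemann function $\beta$. The function
\[
t\mapsto\inf_x\big(P_t(\beta\circ h)(x)-\beta(h(x))\big)
\]
is superadditive, and it is at most $kt+C$ by \eqref{eq:exact}. It is therefore at most $kt$. By \eqref{eq:push}, the map $\phi=\exp_h(-D\nabla\beta)$ has the required property.
\end{proof}

\section{Two examples}\label{sect:ex}

\subsection{A target with a flat slab}
That uniqueness needs some condition on $Y$ is pointed out in \cite{RS}. For a concrete example, let $Y=\RR\times\HH^2$ with the metric $ds^2+a(s)^2g_{\HH^2}$. Here $a$ is smooth, convex, equal to $1$ on $[-1,1]$ and comparable to $\cosh s$. This is a Hadamard manifold that is bi-Lipschitz to $\HH^3$. The inclusions $\HH^2\to\{s\}\times\HH^2$, $|s|\leq1$, are totally geodesic and at bounded distance from each other. They have positive drift by Proposition \ref{prop:drift}. So (a) holds in Theorem \ref{thm:iff} and (b) fails.

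\subsection{Symmetric spaces of equal rank}
Let $X$ be the product of two hyperbolic planes of curvatures $-1$ and $-3$, with upper half plane coordinates $(x_i,y_i)$. Let $Y=\mathrm{PGL}_3(\RR)/\mathrm{PO}(3)$, with base point $o$. Consider the map
\[
F=g\cdot o,\qquad g=\begin{pmatrix}y_1&0&x_1\\0&y_2&x_2\\0&0&1\end{pmatrix}.
\]
It comes from an injective homomorphism between the solvable Iwasawa groups of two symmetric spaces of equal rank. Fisher and Whyte \cite{FW} proved that such maps are quasi-isometric embeddings, and this one is essentially their example.

A positive multiple of $\beta(g\cdot o)=\log(|\det g|^{1/3}|g^{-1}e_1|)$ is a Busemann function on $Y$. We compute
\[
\beta\circ F=\tfrac13(\log y_2-2\log y_1),\qquad\Delta(\beta\circ F)=\tfrac13(-3+2)<0 .
\]
So $\ell(F)<0$. By Theorem \ref{thm:far}, every heat flow in $[F]$ escapes at linear speed. In particular, no harmonic map is at bounded distance from $F$.

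\appendix
\section{The heat flow from a continuous map}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:HE}]
(i) This is a parabolic form of Cheng's lemma \cite{Cheng}. Shift time to the interval $[0,\delta]$, and let $y$ be the center of the ball in $Y$. The Bochner formula gives $(\Delta-\partial_t)|du|^2\geq2|\nabla du|^2-2\kappa|du|^2$. On $B(x,1)$, the function $\chi=1-d(x,\cdot)^2$ satisfies $|\nabla\chi|\leq2$ and $\Delta\chi\geq-C$ in the barrier sense. Absorbing the cross term, we get $(\Delta-\partial_t)(t\chi^2|du|^2)\leq$ no worse than a multiple of $|du|^2$ from below; precisely,
\[
(\Delta-\partial_t)(t\chi^2|du|^2)\geq-C|du|^2,\qquad C=C(n,\kappa).
\]
Hence $t\chi^2|du|^2+C\,d_y^2\circ u$ is a subsolution. It is at most $CR^2$ on the parabolic boundary, and the maximum principle gives (i).

(ii) For two solutions, $d(u,u')^2$ is a subsolution that is bounded on bounded time intervals. So monotonicity and uniqueness follow from \eqref{eq:duhamel}.

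For existence, first let $\phi$ be smooth. Exhaust $X$ by smooth compact domains $\Omega$, taking $\Omega=X$ if $X$ is compact. Closed balls in $Y$ are compact, convex and nonpositively curved. So by \cite{Hamilton} there is a solution $u^\Omega$ on $\Omega\times[0,\infty)$ with initial and boundary values $\phi$. Optional stopping for the subsolution $d_{\phi(x)}\circ u^\Omega$ gives
\[
d(u^\Omega(x,t),\phi(x))\leq\EE_x\sup_{s\leq t}d(\phi(W_s),\phi(x)).
\]
The right side does not depend on $\Omega$. By \eqref{eq:tail}, it is bounded uniformly in $x$ for bounded $t$, and it tends to zero locally uniformly as $t\to0$. By (i) and interior parabolic regularity, a subsequence of the $u^\Omega$ converges to the required solution.

A continuous $\phi$ is a uniform limit of smooth maps. Their flows converge uniformly by monotonicity, and smoothly on compact subsets of $X\times(0,\infty)$ by (i) and parabolic regularity.
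\end{proof}

\begin{thebibliography}{99}
\bibitem{BH1} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017).
\bibitem{BH2} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps II: negatively curved manifolds}, J. Eur. Math. Soc. 23 (2021).
\bibitem{BH3} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps III: quotients of Hadamard manifolds}, arXiv:2007.03250.
\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
\bibitem{BrH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{Cheng} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).
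\bibitem{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).
\bibitem{ES} J. Eells and J. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).
\bibitem{FW} D. Fisher and K. Whyte, \emph{Quasi-isometric embeddings of symmetric spaces}, Geom. Topol. 22 (2018).
\bibitem{Gehring} F. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973).
\bibitem{GSV} A. Golberg, T. Sugawa and M. Vuorinen, \emph{Teichm\"uller's theorem in higher dimensions and its applications}, Comput. Methods Funct. Theory 20 (2020).
\bibitem{Hamilton} R. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.
\bibitem{Hartman} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. 19 (1967).
\bibitem{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977).
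\bibitem{Hsu} E. Hsu, \emph{Stochastic analysis on manifolds}, Amer. Math. Soc., 2002.
\bibitem{Kaimanovich} V. Kaimanovich, \emph{Brownian motion and harmonic functions on covering manifolds. An entropic approach}, Soviet Math. Dokl. 33 (1986).
\bibitem{KS} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem{Ledrappier} F. Ledrappier, \emph{Harmonic measures and Bowen-Margulis measures}, Israel J. Math. 71 (1990).
\bibitem{LM} M. Lemm and V. Markovic, \emph{Heat flows on hyperbolic spaces}, J. Differential Geom. 108 (2018); arXiv:1506.04345.
\bibitem{LiTam} P. Li and L.-F. Tam, \emph{The heat equation and harmonic maps of complete manifolds}, Invent. Math. 105 (1991).
\bibitem{LiWang} P. Li and J. Wang, \emph{Harmonic rough isometries into Hadamard space}, Asian J. Math. 2 (1998).
\bibitem{LiYau} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
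\bibitem{M3} V. Markovic, \emph{Harmonic maps between 3-dimensional hyperbolic spaces}, Invent. Math. 199 (2015).
\bibitem{M2} V. Markovic, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017).
\bibitem{MY} G. Martin and C. Yao, \emph{Integrable distortion I: Weil--Petersson circle homeomorphisms and the Schoen conjecture}, arXiv:2610.25580.
\bibitem{RS} J. M. Riestenberg and P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.
\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
\bibitem{SW} H. Sidler and S. Wenger, \emph{Harmonic quasi-isometric maps into Gromov hyperbolic CAT(0)-spaces}, arXiv:1804.06286.
\bibitem{Tosic} O. To\v{s}i\'c, \emph{Harmonic projections in negative curvature II: large convex sets}, arXiv:2310.05796.
\bibitem{Vaisala} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.
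\bibitem{Wang} J. Wang, \emph{The heat flow and harmonic maps between complete manifolds}, J. Geom. Anal. 8 (1998).
\end{thebibliography}

\end{document}
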